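\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\NEXP}{\mathsf{NEXPTIME}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\HG}{\mathrm{HG}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\lit}[1]{\langle #1\rangle}

\title{Complexity of solvability for network coding,\\ index coding and hat guessing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of network coding over a fixed alphabet. For every $q\geq 2$, deciding whether a network is solvable over $q$ symbols is $\NEXP$-complete, already for multicast networks. The decision problems for the guessing number and for the optimal index code length of a digraph are $\NEXP$-complete as well, and approximating either parameter within an additive error of $n^{1-\varepsilon}$ is $\NEXP$-hard. We also prove that deciding the hat guessing game on digraphs is $\NEXP$-complete for every fixed number $q\geq 3$ of colours.
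\end{abstract}

\section{Introduction}

Many communication tasks are lists of functional dependencies. The packet that a router sends is determined by the packets that it receives, and the message that a client wants has to be determined by the packets that reach it. Likewise, the move of a player in a game of partial information is determined by what the player sees. Such a task says which quantity may depend on which, and leaves the functions themselves to the designer. One then wants to know whether suitable functions exist.

In \emph{network coding}, introduced by Ahlswede et al.~\cite{ACLY}, each edge of an acyclic network carries a function of the symbols that enter its tail. A network is \emph{solvable} over an alphabet if these functions can be chosen so that every terminal recovers the messages it demands. In a \emph{multicast} network every terminal demands all messages. In \emph{index coding} \cite{BK,BBJK} there is a single broadcast channel, and a digraph records which messages each client already knows. Riis \cite{Riis} expressed solvability in terms of the \emph{guessing number} of a digraph. Here players at the vertices try to maximize the probability that all of them guess the colours of their own hats. In the \emph{hat guessing game} of Butler et al.~\cite{BHKL} the players instead have to guarantee that at least one guess is right.

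In the language of dependence logic \cite{Vaa}, the last three problems concern the formulae
\[
\bigwedge_{v}\dep(\In(v),v)\qquad\text{and}\qquad\bigvee_{v}\dep(\In(v),v),
\]
where $\In(v)$ is the set of in-neighbours of $v$. The guessing number measures the largest set of assignments that satisfies the conjunction. An index code is a partition of all assignments into such sets. The hat guessing game is winning exactly when the set of all assignments satisfies the disjunction.

Rasala Lehman and Lehman \cite{LL} proved in 2004 that solvability over a given alphabet is $\NP$-hard. Linear index coding is $\NP$-complete \cite{Pee,BBJK}, and hardness results for general index codes have been derived from gap versions of graph colouring \cite{LS,CH}. Linear codes have short descriptions, and they suffice for multicast over large fields \cite{LYC}. Over a fixed alphabet, however, nonlinear codes are more powerful \cite{DFZ,LuS}, and the table of a nonlinear function can be exponentially long. The complexity of these problems has therefore been left between $\NP$ and $\NEXP$. If the alphabet is not prescribed, solvability of general networks is undecidable \cite{Li23}, but this gives no lower bound for a fixed alphabet. For hat guessing even less was known. Butler et al.\ asked how hard it is to decide the game, and Bla\v{z}ej et al.~\cite{BDO}, who repeat the question, report that they know of no hardness result.

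The closest completeness results concern Boolean networks. Bridoux et al.~\cite{BDPR} proved that maximizing the number of fixed points for a given \emph{signed} interaction digraph is $\NEXP$-complete. Recently Bridoux et al.~\cite{BGKR} obtained $\NEXP$-complete problems on unsigned digraphs, such as whether a digraph is the interaction graph of a Boolean network with exactly $k$ fixed points. In both settings a local function is required to depend on each of its inputs. In the problems considered here there are no signs, and any input may be ignored.

In this article we show that, over every fixed alphabet with at least two symbols, multicast solvability and the decision problems for the guessing number and the index code length are $\NEXP$-complete. We also show that hat guessing is $\NEXP$-complete for every fixed number $q\geq 3$ of colours, which answers the question of Butler et al.\ for directed sight graphs. Since $\NP\neq\NEXP$ \cite{SFM}, none of these problems is in $\NP$. This conclusion, like our inapproximability result, needs no complexity assumption.

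Our starting point is Virtema's proof \cite{Vir} that validity for propositional dependence logic is $\NEXP$-complete. That proof represents the Skolem functions of a dependency quantified Boolean formula by dependence atoms, and evaluates them on the set of all assignments. It keeps the matrix of the formula as a propositional subformula. Our problems offer nothing but dependencies, so the matrix has to be eliminated. For existential variables and clauses we adapt the conditional switches and set checkers of Li \cite{Li21}, who works with edges of different alphabet sizes. The main new step is a rigidity lemma. Using one alphabet and multicast demands only, it forces the universal variables to take all their values.

Section~\ref{sec:prelim} defines the problems, and Section~\ref{sec:dqf} presents the quantified formulae that we reduce from. Section~\ref{sec:nc} contains the rigidity lemma and the result on network coding. We treat guessing numbers and index coding in Section~\ref{sec:ic} and hat guessing in Section~\ref{sec:hats}.

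\section{Preliminaries}\label{sec:prelim}

Throughout, $q\geq 2$ is a fixed integer and $A=\{0,\dots,q-1\}$, with addition modulo $q$. Two functions $f,g$ with the same domain are \emph{similar}, written $f\sim g$, if $f(p)=f(p')\Leftrightarrow g(p)=g(p')$ for all $p,p'$. Digraphs are finite and have no loops.

\subsection{Teams and multicast networks}

A \emph{team} over a finite set $V$ of variables is a set $T\subseteq A^V$ of assignments. Its \emph{density} is $|T|/q^{|V|}$. For $P\subseteq V$ and $v\in V$, the team satisfies the \emph{dependence atom} $\dep(P,v)$ if any two of its members that agree on $P$ also agree on $v$.

\begin{definition}
A \emph{multicast instance} $N$ consists of a set $Z$ of \emph{source variables}, a linearly ordered set $Y$ of \emph{coded variables}, and a nonempty family $\R$ of subsets of $Z\cup Y$, called \emph{receivers}. Each $y\in Y$ has a set $\In(y)$ of inputs, which are source variables or earlier coded variables.

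A \emph{code} is a choice of functions $f_y\colon A^{\In(y)}\to A$ for $y\in Y$. It extends each $s\in A^Z$ to an assignment $\hat s\in A^{Z\cup Y}$. The code \emph{serves} a team $G\subseteq A^Z$ if $s\mapsto\hat s|_R$ is injective on $G$ for every $R\in\R$. We write $\val(N)$ for the largest density of a team served by some code, and call $N$ \emph{solvable} if $\val(N)=1$.
\end{definition}

An instance describes an ordinary acyclic multicast network in which every edge carries one symbol. The network has a root that holds $|Z|$ messages, a node for each variable, a further node $y'$ for each $y\in Y$, and a terminal $t_R$ for each $R\in\R$. There are edges from the root to each $z\in Z$, from each $v\in\In(y)$ to $y'$, from $y'$ to $y$, and from each $v\in R$ to $t_R$. The node of a variable has a single incoming edge, so we may assume that it forwards its input. In a solution, the $|Z|$ edges leaving the root carry a bijective image of the messages, so we may regard their symbols as the messages. Hence the network is solvable over $A$ if and only if $N$ is solvable.

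\subsection{Guessing numbers, index codes and hat games}

Let $D$ be a digraph with vertex set $V$. A \emph{$D$-team} is a team over $V$ that satisfies $\dep(\In(v),v)$ for all $v\in V$. Equivalently, there are \emph{local functions} $f_v\colon A^{\In(v)}\to A$ such that $t(v)=f_v(t|_{\In(v)})$ for all members $t$ and all $v$. Let $M_q(D)$ be the largest size of a $D$-team. The \emph{guessing number} of $D$ is $g_q(D)=\log_q M_q(D)$.

An \emph{index code} of length $\ell$ for $D$ is a map $E\colon A^V\to A^\ell$ such that, for every $v$, the value $x(v)$ is determined by $E(x)$ and $x|_{\In(v)}$. Let $\ell_q(D)$ be the least length of such a code. A \emph{feedback set} is a set $S\subseteq V$ such that $D-S$ is acyclic. The following facts are known. The code in the proof is that of Effros et al.~\cite{EEL}.

\begin{proposition}\label{prop:basic}
We have $\ell_q(D)\geq |V|-g_q(D)$. If $S$ is a feedback set, then the members of a $D$-team have distinct restrictions to $S$, and so $g_q(D)\leq|S|$. If moreover $g_q(D)=|S|$, then $\ell_q(D)=|V|-|S|$.
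\end{proposition}
\begin{proof}
The fibres of an index code are $D$-teams, which gives the first claim. The values on $S$ determine the remaining values in topological order, which gives the second. Now let $T$ be a $D$-team of size $q^{|S|}$. Given $x\in A^V$, take the unique $t\in T$ that agrees with $x$ on $S$, and broadcast $x(v)-t(v)$ for all $v\notin S$. Then $x-t$ is known to everyone. From $x|_{\In(v)}$ one obtains $t|_{\In(v)}$, then $t(v)$, and then $x(v)$.
\end{proof}

A \emph{hat game} is a pair $(D,h)$, where $h(v)$ is the number of possible colours of the player $v$. Games with varying $h$ were studied in \cite{KL21}. The player $v$ \emph{sees} the players in $\In(v)$. A \emph{strategy} gives each player a guess of its own colour as a function of the colours that it sees. The game is \emph{winning} if there is a strategy under which, for every colouring, at least one player is right. We write $(D,q)$ if $h$ has the constant value $q$. The \emph{hat guessing number} $\HG(D)$ is the largest $q$ for which $(D,q)$ is winning. Removing colours can only help the players, so $(D,q)$ is winning if and only if $\HG(D)\geq q$.

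\section{Dependency quantified formulae}\label{sec:dqf}

In a dependency quantified Boolean formula, each existential variable comes with the set of universal variables on which it may depend. Truth of such formulae is $\NEXP$-complete \cite{PRA}. We use a slightly more general notion, for which it is easy to obtain a gap.

\begin{definition}
A \emph{dependency quantified formula} $\Phi$ consists of a nonempty set $X$ of \emph{universal variables} and a set $U$ of \emph{relays}, all ranging over $A$, of Boolean \emph{existential variables} $\beta_1,\dots,\beta_k$ with \emph{dependency sets} $P_1,\dots,P_k\subseteq X\cup U$, and of a \emph{matrix} $\varphi$. The matrix is a formula in conjunctive normal form over the atoms $\beta_i$ and $(x=c)$, where $x\in X$ and $c\in A$.

An \emph{interpretation} chooses a function $A^X\to A$ for each relay and a function $A^{P_i}\to\{0,1\}$ for each $\beta_i$. It gives $\varphi$ a truth value at each $s\in A^X$. We write $\val(\Phi)$ for the maximum, over all interpretations, of the density of the set of those $s$ at which $\varphi$ is true.
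\end{definition}

For $q=2$ and $U=\emptyset$, the condition $\val(\Phi)=1$ is the truth of a dependency quantified Boolean formula. The gap comes from the following theorem.

\begin{theorem}[\cite{BFL,FL}]\label{thm:mip}
Every language in $\NEXP$ has a two-prover one-round proof system. That is, a polynomial time verifier draws a uniform string $\rho\in\{0,1\}^r$, computes from the input and $\rho$ one question for each of two provers, and decides on the basis of the input, $\rho$ and the answers. Each answer is a function of the corresponding question. On a yes-instance, some provers are accepted for every $\rho$. On a no-instance, all provers are accepted with probability at most $1/2$.
\end{theorem}

\begin{proposition}\label{prop:gap}
It is $\NEXP$-hard to distinguish between $\val(\Phi)=1$ and $\val(\Phi)\leq 1-\frac1{4q}$.
\end{proposition}
\begin{proof}
Fix a proof system as above and an input. We may assume that questions and answers are bit strings of a fixed polynomial length. Take $r+2$ universal variables, read them as a number in base $q$, and let $\rho$ be its residue modulo $2^r$. The statistical distance of $\rho$ from the uniform distribution is at most $2^r/q^{r+2}\leq 1/4$.

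For each bit $Q=Q(\rho)$ of each question, introduce a new universal variable $m_Q$, a relay $u_Q$, and existential variables $\beta_{Q,c}$, for $c\in A$, with dependency set $\{u_Q\}$. Each answer bit of a prover is an existential variable. Its dependency set consists of $m_Q$ and $u_Q$ for all bits $Q$ of the question to that prover. The matrix states that the verifier accepts and that
\[
\beta_{Q,c}\leftrightarrow\bigl(m_Q+Q(\rho)=c\bigr)\qquad\text{for all $Q$ and $c$.}
\]
This condition is computed by a circuit of polynomial size. We put it into conjunctive normal form by adding, for each gate, an existential variable with dependency set $X\cup U$.

On a yes-instance, let $u_Q=m_Q+Q(\rho)$, let $\beta_{Q,c}$ state that $u_Q=c$, and answer as the successful provers do. This shows that $\val(\Phi)=1$.

Conversely, suppose that some interpretation makes the matrix true on a team $G$ of density greater than $1-\frac1{4q}$. The sum $m_Q+Q(\rho)$ is uniformly distributed, so it takes all $q$ values on $G$. On $G$ it is determined by the variables $\beta_{Q,c}$, and hence by $u_Q$. Since $u_Q$ has only $q$ possible values, there is a permutation $\tau_Q$ of $A$ such that $u_Q=\tau_Q(m_Q+Q(\rho))$ on $G$. Consider provers who share the random values $m_Q$, compute $u_Q$ from their questions by this equation, and answer according to the interpretation. They are accepted on all of $G$. The values $m_Q$ are independent of $\rho$, so we can fix them without lowering the probability of acceptance. For uniform $\rho$ this probability then exceeds $1-\frac1{4q}-\frac14>\frac12$. Thus the input is a yes-instance.
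\end{proof}

\section{Computational complexity of network coding}\label{sec:nc}

A multicast instance cannot name a symbol or prescribe a function. We first construct an instance of constant size whose solution is nevertheless unique up to renaming of symbols. We then use it to encode dependency quantified formulae.

\subsection{A rigid instance}

Let $\Omega=A^3$, with projections $\pi_1,\pi_2,\pi_3$. A function $\Omega\to A$ is \emph{balanced} if it takes every value $q^2$ times. Let $\B$ be the set of balanced functions. A family of functions on $\Omega$ is \emph{separating} if any two distinct points are distinguished by one of its members.

Our instance has a variable for every balanced function and a receiver for every separating family. Using a whole structure as a gadget is a familiar device in constraint satisfaction. The following lemma describes the solutions of this instance. The last step of its proof is the usual passage from edges to vertices, as in Whitney's theorem on line graphs.

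\begin{lemma}[Rigidity]\label{lem:rigid}
Suppose that a function $f^*\colon\Omega\to A$ is given for each $f\in\B$, that $\pi_i^*=\pi_i$ for $i=1,2,3$, and that $\{f^*\mid f\in F\}$ is separating whenever $F\subseteq\B$ is separating. Then there are permutations $\sigma_1,\sigma_2,\sigma_3$ of $A$ such that
\[
f^*\sim f\circ(\sigma_1\times\sigma_2\times\sigma_3)\qquad\text{for all }f\in\B.
\]
\end{lemma}
\begin{proof}
By a \emph{pair} we mean a two-element subset of $\Omega$, and we write $pp'$ for $\{p,p'\}$. For a pair $e$, let
\[
C(e)=\{f\in\B\mid f\text{ is constant on }e\},\qquad
C^*(e)=\{f\in\B\mid f^*\text{ is constant on }e\}.
\]
By the hypothesis, $C^*(e)$ is not separating. Hence there is a pair $\mu(e)$ with $C^*(e)\subseteq C(\mu(e))$.

A balanced function is constant on exactly $q\binom{q^2}{2}$ pairs. By convexity, every function $\Omega\to A$ is constant on at least that many. Thus $\sum_e|C^*(e)|\geq\sum_e|C(e)|$. By symmetry all the sets $C(e)$ have the same size, so the last sum equals $\sum_e|C(\mu(e))|$. Therefore
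\begin{equation}\label{eq:mu}
C^*(e)=C(\mu(e))\qquad\text{for every pair }e.
\end{equation}

We next show that $\mu$ preserves triangles. Let $e_1,e_2,e_3$ be the images, in any order, of the three pairs in a three-element set. By \eqref{eq:mu} and the transitivity of equality, $C(e_1)\cap C(e_2)\subseteq C(e_3)$. We claim that $e_3\subseteq e_1\cup e_2$. Otherwise $e_3=rr'$ with $r\notin e_1\cup e_2$. If $e_1\cup e_2\cup\{r'\}$ has at most four points, give them the value $0$ and give $r$ the value $1$. If it has five points, then the three pairs are disjoint, and we give $e_1\cup\{r\}$ the value $0$ and $e_2\cup\{r'\}$ the value $1$. As $q^2\geq4$, either partial function extends to a balanced function. That function lies in $C(e_1)\cap C(e_2)$ but not in $C(e_3)$, a contradiction.

It follows that every point of $e_1\cup e_2\cup e_3$ lies in at least two of the three pairs. Consequently the pairs are either all equal or the three sides of a triangle.

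The first case does not occur. Suppose that $\mu(pp')=\mu(pp'')=\mu(p'p'')=e$. The function $\pi_1^*=\pi_1$ is constant on some, but not all, pairs containing $p$. By \eqref{eq:mu}, there is therefore a point $w\neq p$ with $\mu(pw)\neq e$, and clearly $w\notin\{p',p''\}$. The sets $\{p,p',w\}$ and $\{p,p'',w\}$ both yield triangles. So $\mu(p'w)$ and $\mu(p''w)$ both equal the symmetric difference of $e$ and $\mu(pw)$. Then $\{p',p'',w\}$ yields two equal pairs and a different one, which is impossible.

Now fix $p$. The $q^3-1\geq7$ pairs $\mu(pw)$, for $w\neq p$, are distinct and intersect pairwise. Four or more such pairs have a unique common point, which we call $\sigma(p)$. If $p\neq p'$, then $\sigma(p)\neq\sigma(p')$, since otherwise the sides $\mu(pp'),\mu(pw),\mu(p'w)$ of a triangle would have a common point. Thus $\sigma$ is a permutation of $\Omega$, and $\mu(pp')=\sigma(p)\sigma(p')$. Now \eqref{eq:mu} says that $f^*\sim f\circ\sigma$ for all $f\in\B$. In particular $\pi_i\sim\pi_i\circ\sigma$, so the $i$th coordinate of $\sigma(p)$ is an injective function $\sigma_i$ of the $i$th coordinate of $p$.
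\end{proof}

\subsection{The solvability problem}

We begin with the upper bounds for all of our problems.

\begin{lemma}\label{lem:upper}
The following problems are in $\NEXP$: whether an acyclic network is solvable over $A$, whether $g_q(D)\geq k$, whether $\ell_q(D)\leq k$, and whether $\HG(D)\geq q$.
\end{lemma}
\begin{proof}
Guess the tables of the coding and decoding functions, the team, the index code (of length at most $|V|$), or the strategy. Each object has exponential size, and it can be checked by going through all assignments or all pairs of assignments.
\end{proof}

For the lower bound we use two extra sources $a$ and $b$. As in the switches of \cite{Li21}, a literal is represented by a variable that carries $a$ when the literal is true and $b$ when it is false.

\begin{lemma}\label{lem:main}
From a dependency quantified formula $\Phi$ one can compute in polynomial time a multicast instance $N$ with the following properties.
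\begin{enumerate}
\item If $\val(\Phi)=1$, then $N$ is solvable.
\item If $\val(N)>1-q^{-3}$, then $1-\val(\Phi)\leq q^2\bigl(1-\val(N)\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set of source variables is $Z=X\cup\{a,b\}$. The coded variables are as follows.
\begin{itemize}
\item Each relay $u\in U$ is a coded variable with input set $X$.
\item For $x\in X$ and $f\in\B\setminus\{\pi_1,\pi_2,\pi_3\}$ there is a variable $[f]_x$ with inputs $x,a,b$. We also write $[\pi_1]_x,[\pi_2]_x,[\pi_3]_x$ for $x,a,b$, respectively.
\item For each $\beta_i$ there are variables $\lit{\beta_i}$ and $\lit{\neg\beta_i}$ with input set $P_i\cup\{a,b\}$.
\end{itemize}
For $c\in A$ and for a permutation $\tau$ of $A$, the following functions are balanced:
\[
S_c(\xi,a,b)=\begin{cases}a&\text{if }\xi=c,\\ b&\text{otherwise,}\end{cases}\qquad
\bar S_c(\xi,a,b)=S_c(\xi,b,a),\qquad
L_\tau(\xi,a,b)=\tau(a)-b.
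\]
We let $\lit{x=c}$ denote $[S_c]_x$ and $\lit{\neg(x=c)}$ denote $[\bar S_c]_x$. Every literal $\lambda$ now has a variable $\lit\lambda$. Fix some $x_0\in X$. The receivers are
\begin{itemize}
\item[(R1)] $(X\setminus\{x\})\cup\{[f]_x\mid f\in F\}$, for each $x\in X$ and each separating $F\subseteq\B$;
\item[(R2)] $X\cup\{\lit\lambda,[L_\tau]_{x_0}\}$, for each literal $\lambda$ of the form $\beta_i$ or $\neg\beta_i$ and each $\tau$;
\item[(R3)] $X\cup\{\lit{\beta_i},\lit{\neg\beta_i}\}$, for each $i$;
\item[(R4)] $X\cup\{b\}\cup\{\lit\lambda\mid\lambda\in K\}$, for each clause $K$ of $\varphi$.
\end{itemize}
Since $q$ is fixed, the construction takes polynomial time.

Suppose first that some interpretation makes $\varphi$ true everywhere. Let the relays follow this interpretation, and let $[f]_x$ carry $f(x,a,b)$. For an existential literal $\lambda$, let $\lit\lambda$ carry $a$ if $\lambda$ is true and $b$ otherwise. The remaining literals obey the same rule, by the definition of $S_c$ and $\bar S_c$. The receivers (R1) decode because $F$ is separating. The receivers (R2) decode because $\tau(a)-b$ and either one of $a,b$ determine the other. The receivers (R3) get both $a$ and $b$. So do the receivers (R4), because every clause contains a true literal. Thus $N$ is solvable.

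Suppose next that a code serves a team $G$ of density $1-\delta$, where $\delta<q^{-3}$. Let $x\in X$. Fixing the values of $X\setminus\{x\}$ partitions $A^Z$ into cubes of $q^3$ points, and one of these cubes is contained in $G$. Let $f^*\colon\Omega\to A$ be the function of $(x,a,b)$ carried by $[f]_x$. The receivers (R1) decode on that cube, so Lemma~\ref{lem:rigid} applies and gives permutations $\sigma^x_1,\sigma^x_2,\sigma^x_3$. Define a permutation $\theta$ of $A^X$ by $\theta(s)(x)=\sigma^x_1(s(x))$.

Once $s\in A^X$ is fixed, each $\lit\lambda$ is a function of $(a,b)\in A^2$. Say that $\lambda$ is \emph{on} at $s$ if this function is similar to $(a,b)\mapsto a$, and \emph{off} at $s$ if it is similar to $(a,b)\mapsto b$. By Lemma~\ref{lem:rigid}, a literal $(x=c)$ or $\neg(x=c)$ is on at $s$ if it is true at $\theta(s)$, and it is off otherwise.

We define an interpretation of $\Phi$. At $\theta(s)$, each relay takes the value that the code gives it at $s$, and $\beta_i$ is true if and only if it is on at $s$. Since $\lit{\beta_i}$ has input set $P_i\cup\{a,b\}$ and $\theta$ acts on each coordinate separately, the value of $\beta_i$ is a function of the values of $P_i$.

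Call $s$ \emph{good} if $\{s\}\times A^2\subseteq G$. The assignments that are not good have density at most $q^2\delta$. It therefore suffices to show that $\varphi$ is true at $\theta(s)$ for every good $s$.

Fix a good $s$ and an existential literal $\lambda$. Consider two points of $A^2$ that differ in both coordinates. Their images under $\sigma_2^{x_0}\times\sigma_3^{x_0}$ also differ in both coordinates, so for some $\tau$ the expression $\tau(a)-b$ vanishes on both images. By Lemma~\ref{lem:rigid}, the variable $[L_\tau]_{x_0}$ does not distinguish the two points. By (R2), the variable $\lit\lambda$ does. Hence each fibre of $\lit\lambda$ lies within a row or a column of $A^2$. There are at most $q$ fibres, so each is a full row or a full column. Every row meets every column, so the fibres are all rows or all columns. Thus $\lambda$ is on or off at $s$.

By (R3), exactly one of $\beta_i$ and $\neg\beta_i$ is on at $s$. It follows that every literal that is false at $\theta(s)$ is off at $s$. If all literals of a clause were false, its receiver (R4) would get only $s$ and functions of $b$, and it could not recover $a$. Hence $\varphi$ is true at $\theta(s)$.
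\end{proof}

Combining Lemmas~\ref{lem:upper} and~\ref{lem:main} with Proposition~\ref{prop:gap} gives our first main result.

\begin{theorem}\label{thm:nc}
For every $q\geq2$, solvability of acyclic networks over an alphabet of size $q$ is $\NEXP$-complete, and it remains so for multicast networks. Moreover, it is $\NEXP$-hard to distinguish solvable multicast instances from those with $\val(N)\leq1-\frac1{4q^3}$.
\end{theorem}

\section{Guessing numbers and index coding}\label{sec:ic}

In a digraph each variable is decoded only once, whereas a multicast instance has many receivers for the same source. We bridge this difference with a variant of the butterfly construction of Dougherty and Zeger \cite{DZ}, and check that it preserves the gap.

\begin{lemma}\label{lem:digraph}
From a multicast instance $N$ one can compute in polynomial time a digraph $D$ and a feedback set $S$ with the following properties.
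\begin{enumerate}
\item If $N$ is solvable, then $M_q(D)=q^{|S|}$.
\item If $M_q(D)=(1-\delta)q^{|S|}$, then $\val(N)\geq1-2q\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The vertices of $D$ are the variables of $N$ together with new vertices $e_z$ and $w_{R,z}$, for $z\in Z$ and $R\in\R$. Put $W_z=\{w_{R,z}\mid R\in\R\}$ and $W=\bigcup_zW_z$. The in-neighbours of a coded variable are its inputs in $N$, and
\[
\In(e_z)=\{z\}\cup W_z,\qquad
\In(z)=\{e_z\}\cup W_z,\qquad
\In(w_{R,z})=R\cup\{e_z\}\cup(W_z\setminus\{w_{R,z}\}).
\]
Then $S=Z\cup W$ is a feedback set.

If $N$ is solvable, extend each assignment of $S$ by the solution and by $e_z=z+\sum_Rw_{R,z}$. Since each $R$ determines $z$, the result is a $D$-team of size $q^{|S|}$.

Now let $T$ be a $D$-team of size $(1-\delta)q^{|S|}$. Its local functions at $Y$ form a code for $N$. Its restriction $T'\subseteq A^Z\times A^W$ to $S$ has density $1-\delta$, by Proposition~\ref{prop:basic}. Let $G$ be the set of those $s\in A^Z$ for which $\{w\mid(s,w)\notin T'\}$ has density less than $\frac1{2q}$. By Markov's inequality, $G$ has density at least $1-2q\delta$. We show that the code serves $G$.

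Let $s,s'\in G$ satisfy $\hat s|_R=\hat s'|_R$, and let $z\in Z$. Partition $A^W$ into lines of $q$ points on which only $w_{R,z}$ varies. The set of $w$ with $(s,w)\notin T'$ or $(s',w)\notin T'$ has density less than $1/q$, so some line $\Lambda$ avoids it. The $q$ members of $T$ above $\{s\}\times\Lambda$ have distinct values at $w_{R,z}$, and they agree on $\In(w_{R,z})\setminus\{e_z\}$. Hence they take all $q$ values at $e_z$. Choose any $t'\in T$ above $\{s'\}\times\Lambda$, and then $t\in T$ above $\{s\}\times\Lambda$ with $t(e_z)=t'(e_z)$. These two assignments agree on $\In(w_{R,z})$, and hence on $w_{R,z}$. So they agree on $\In(z)$, and hence $s(z)=s'(z)$. As $z$ was arbitrary, $s=s'$.
\end{proof}

\begin{theorem}\label{thm:ic}
Let $q\geq2$. Given a digraph $D$ and an integer $k$, it is $\NEXP$-complete to decide whether $g_q(D)\geq k$, and it is $\NEXP$-complete to decide whether $\ell_q(D)\leq k$. For every $\varepsilon>0$, it is $\NEXP$-hard to approximate either parameter within an additive error of $n^{1-\varepsilon}$ on digraphs with $n$ vertices.
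\end{theorem}
\begin{proof}
Let $c=-\log_q(1-\frac1{8q^4})>0$. By Theorem~\ref{thm:nc} and Lemma~\ref{lem:digraph}, it is $\NEXP$-hard to distinguish $g_q(D)=|S|$ from $g_q(D)\leq|S|-c$, given $D$ and a feedback set $S$. By Proposition~\ref{prop:basic}, we have $\ell_q(D)=|V|-|S|$ in the first case and $\ell_q(D)\geq|V|-|S|+c$ in the second. With Lemma~\ref{lem:upper}, this proves completeness.

The parameter $M_q$ is multiplicative under disjoint unions. Indeed, a product of teams for the components is a team for the union, and every team for the union is contained in the product of its projections. For $t$ disjoint copies of $D$, both gaps therefore grow to at least $tc$. A value of $t$ polynomial in $|V|$ ensures that $tc>2(t|V|)^{1-\varepsilon}$.
\end{proof}

We also obtain the unsigned counterpart of the theorem of \cite{BDPR}. The \emph{interaction graph} of a Boolean network $f\colon\{0,1\}^V\to\{0,1\}^V$ has an arc from $u$ to $v$ exactly when the component $f_v$ depends on the coordinate $u$.

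\begin{corollary}
It is $\NEXP$-complete to decide, given a digraph and an integer $k$, whether the digraph is the interaction graph of a Boolean network with at least $2^k$ fixed points.
\end{corollary}
\begin{proof}
For membership, guess the table of the network. For hardness, add to $D$ a new vertex $o$ with no in-neighbours and with arcs to all other vertices. In a network with this interaction graph, $f_o$ is constant, so there are at most $M_2(D)$ fixed points. To attain the bound, let $f_o=0$. When $o$ has the value $0$, let each $v$ use its local function for a largest $D$-team. When $o$ has the value $1$, let $v$ use the parity of $\In_D(v)$ or its negation, chosen to differ from that local function. The interaction graph is then the prescribed one.
\end{proof}

\section{The hat guessing problem}\label{sec:hats}

We use an observation from the hardness proof in \cite{Vir}: the complement of the graph of a Boolean function is again the graph of a function. Say that a player with two colours \emph{computes} $F$ if it guesses $1-F$. Such a player is wrong exactly when its colour equals $F$. Every strategy of a two-colour player computes some function, so an acyclic set of these players acts as a circuit. The next lemma adds players who win exactly when this circuit decodes correctly.

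\begin{lemma}\label{lem:hat24}
From a digraph $D$ and a feedback set $S$ with $|S|\geq2$ one can compute in polynomial time a hat game, with two or four colours per player, that is winning if and only if $g_2(D)=|S|$.
\end{lemma}
\begin{proof}
Let $S=\{1,\dots,m\}$, ordered cyclically. Each vertex $u\notin S$ is a player with two colours who sees $\In_D(u)$. For each $v\in S$ there are four players:
\begin{center}
\begin{tabular}{ccl}
player&colours&sees\\\hline
$v$&4&$t_v$ and $y_v$\\
$t_v$&2&$\In_D(v)$\\
$y_v$&2&$r_v$\\
$r_v$&4&$v$ and $r_{v-1}$
\end{tabular}
\end{center}
We use $t_v$ and $y_v$ also for the colours of these players.

Suppose that $T$ is a binary $D$-team of size $2^m$, with local functions $f_u$. Write the colour of $v\in S$ as a pair of bits $(d_v,l_v)$, and the colour of $r_v$ as $(b_v,c_v)$. Let $u\notin S$ compute $f_u$ and let $t_v$ compute $f_v$, where only the first bit of a player in $S$ is read. Let $y_v$ compute $b_v$, and let $v$ guess $(t_v,y_v)$. Finally, $r_1$ guesses $(1-l_1,c_m)$, and $r_v$ guesses $(1-l_v,1-c_{v-1})$ for $v>1$.

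Assume that everyone is wrong. Some member of $T$ has the values $d_1,\dots,d_m$ on $S$. As $D-S$ is acyclic, its other values are the colours of the players $u\notin S$. Thus $t_v=d_v$ for all $v\in S$. Since $v$ is wrong, $b_v=y_v=1-l_v$. So each $r_v$ is wrong in its second bit. This gives $c_1=c_2=\dots=c_m$ and $c_1\neq c_m$, a contradiction. Hence the strategy is winning.

Conversely, fix a winning strategy, and let $\gamma_v(t_v,y_v)$ be the guess of $v\in S$. Choose a set $B_v$ of two colours of $r_v$ on which the function computed by $y_v$ takes the same value $\eta_v$. Choose a set $C_v$ of two colours of $v$ that contains neither $\gamma_v(0,\eta_v)$ nor $\gamma_v(1,\eta_v)$. Each $p\in\prod_vC_v$ extends uniquely to the players $u\notin S$ and $t_v$ so that all of these are wrong. Restrict these extensions to the vertices of $D$ and identify each $C_v$ with $\{0,1\}$. We obtain a binary team $T$ of size $2^m$ that satisfies $\dep(\In_D(u),u)$ for every $u\notin S$.

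Fix $p$ and $i\in S$. We colour the remaining players. Give $r_i$ a colour that it guesses for neither of the two colours of $r_{i-1}$ in $B_{i-1}$. Then, for $v=i+1,\dots,i-1$ in cyclic order, give $r_v$ a colour in $B_v$ that differs from its guess. Give each $y_v$ the value that it computes. For $v\neq i$ we have $y_v=\eta_v$, so $v$ is wrong. Thus all players other than $i$ are wrong, and $i$ must be right. As $p(i)\in C_i$, this forces $y_i=1-\eta_i$. Therefore
\[
p(i)=\gamma_i(t_i,1-\eta_i).
\]
This holds for every $p$, and $t_i$ is a function of the colours of $\In_D(i)$. Hence $T$ satisfies $\dep(\In_D(i),i)$ for every $i\in S$, and $T$ is a $D$-team.
\end{proof}

It remains to give all players the same number of colours. To raise the number of colours we use the classical sum strategy on a clique.

\begin{lemma}\label{lem:raise}
From a hat game $(D,h)$ with $h\leq q$ one can compute in polynomial time a digraph $D'$ such that $(D',q)$ is winning if and only if $(D,h)$ is winning.
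\end{lemma}
\begin{proof}
Give each player $v$ a set of $q-h(v)$ new \emph{helpers}, and let $K_v$ consist of $v$ and its helpers. The members of $K_v$ see each other. In addition, $v$ sees $K_u$ for every $u\in\In_D(v)$.

Suppose that $(D,h)$ is winning, and let $\Sigma_v$ be the sum of the colours in $K_v$ modulo $q$. For each $j\in\{h(v),\dots,q-1\}$, one helper guesses the colour that would make $\Sigma_v=j$. If all helpers are wrong, then the sums form a colouring for $(D,h)$. Each $v$ guesses the colour that would make $\Sigma_v$ equal to its guess in that game, and so some $v$ is right.

Conversely, fix a winning strategy for $(D',q)$. Each helper of $v$ is right on a fraction $1/q$ of the colourings of $K_v$, so all of them are wrong on a fraction at least $h(v)/q$. By averaging, we can fix their colours and a set of $h(v)$ colours of $v$ for which they are all wrong. Doing so for every $v$ leaves a winning strategy for $(D,h)$.
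\end{proof}

For three colours we also need to lower the number of colours. The layers in the next proof use the hashing strategy known for complete bipartite graphs \cite{BHKL,GG}.

\begin{lemma}\label{lem:lower}
From a digraph $D$ one can compute in polynomial time a hat game, with two or three colours per player, that is winning if and only if $(D,9)$ is winning.
\end{lemma}
\begin{proof}
Let $X_0=\{0,1,2\}^2$ be the set of nine colours. We replace each vertex $v$ by the following gadget of constant size. For $i=1,2,3$, the \emph{layer} $L_i$ has one three-colour player for each injection $\iota\colon\{0,1,2\}\to X_{i-1}$, and $X_i$ is the set of colourings of $L_i$. There are also two pairs $(o_1,e_1)$ and $(o_2,e_2)$ of players, where $o_j$ has three colours and $e_j$ has two. The \emph{output} of the gadget is the pair of colours of $o_1$ and $o_2$. Its \emph{input} is the tuple of outputs of the gadgets of $\In_D(v)$. The layer $L_1$ sees the input, $L_2$ sees $L_1$, and $L_3$ sees $L_2$. The players $o_j$ and $e_j$ see each other and $L_3$.

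Suppose that $(D,9)$ has a winning strategy. Let $x_0\in X_0$ be the guess of $v$ on the input of its gadget, and let $x_i$ be the colouring of $L_i$. The player $\iota$ of $L_i$ guesses $j$ if $x_{i-1}=\iota(j)$, and guesses $0$ if there is no such $j$. For a given $x_i$, at most two values of $x_{i-1}$ make all of $L_i$ wrong, because any three values are enumerated by some $\iota$. Thus, if all layers are wrong, $x_3$ leaves at most eight candidates for $x_0$. Let $(\nu_1,\nu_2)\in X_0$ be a non-candidate, chosen as a function of $x_3$.

The pair $(o_j,e_j)$ assumes that the colour of $o_j$ is not $\nu_j$, and regards the other two colours as a bit. Then $e_j$ guesses that their bits are equal, and $o_j$ guesses that they differ. If both are wrong, the colour of $o_j$ is $\nu_j$. Hence, if every player were wrong, the outputs would form a colouring of $D$ on which every vertex is wrong. So the new game is winning.

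Conversely, fix a winning strategy for the new game. Say that an input $\xi$ of a gadget \emph{blocks} an output $c$ if, under the input $\xi$, no colouring of the gadget with output $c$ makes all of its players wrong. We claim that any eight inputs leave some output that none of them blocks. For any two views of a layer, one colouring of the layer is wrong under both, since each player has three colours. We can therefore handle the eight inputs with four colourings of $L_1$, these with two colourings of $L_2$, and these with one colouring of $L_3$. Given that colouring, $e_j$ is right on three of the six colourings of $(o_j,e_j)$ and $o_j$ is right on two. Some colouring thus makes both wrong, and the claim follows.

Call $v$ \emph{idle} if some output $c_v$ of its gadget is blocked by no input. If $v$ is not idle, then every input blocks at most one output. Otherwise that input and at most seven others would block all nine.

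We now define a strategy for $(D,9)$. Each vertex replaces the colour of every idle in-neighbour $u$ by $c_u$, and regards the result as an input of its gadget. A vertex that is not idle guesses the output blocked by this input, if there is one. All other guesses are arbitrary. Suppose that some colouring makes every vertex wrong, and replace the colour of each idle $v$ by $c_v$. In the resulting colouring, the colour of no vertex is blocked by the colours of its in-neighbours. We can then colour all gadgets, with these outputs, so that every player is wrong. This contradiction shows that $(D,9)$ is winning.
\end{proof}

\begin{theorem}\label{thm:hats}
For every $q\geq3$, it is $\NEXP$-complete to decide whether a digraph $D$ satisfies $\HG(D)\geq q$.
\end{theorem}
\begin{proof}
Membership is part of Lemma~\ref{lem:upper}. By Theorem~\ref{thm:nc} and Lemma~\ref{lem:digraph}, applied to the binary alphabet, it is $\NEXP$-hard to decide whether $g_2(D)=|S|$ for a given feedback set $S$ with $|S|\geq2$. For $q\geq4$, hardness now follows from Lemmas~\ref{lem:hat24} and~\ref{lem:raise}. For $q=3$, start from the case $q=9$ and apply Lemmas~\ref{lem:lower} and~\ref{lem:raise}.
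\end{proof}

The bound $q\geq3$ is sharp, since $(D,2)$ is winning exactly when $D$ has a directed cycle. On a cycle, one player computes the negation of its predecessor and the others copy their predecessors, so they cannot all be wrong. An acyclic digraph can be coloured in topological order so that everyone is wrong.

\section{Conclusion}

Over every fixed alphabet with at least two symbols, we have shown that network coding, index coding and the guessing number give $\NEXP$-complete decision problems. The same holds for hat guessing with three or more colours. It follows that solutions are unlikely to have short descriptions. If every solvable multicast network over $A$ had a solution given by circuits of polynomial size, one could guess the circuits and verify them with a universal quantifier, and $\NEXP$ would equal $\Sigma_2^p$. The same applies to winning strategies for three colours.

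Our constructions use one-way arcs in an essential way, and they do not settle the complexity of $g_q$, $\ell_q$ or $\HG$ on undirected graphs. For hat guessing the undirected case is different at least for three colours, where Kokhas and Latyshev \cite{KL19} have described the winning graphs explicitly. Our inapproximability result is additive. We do not know whether approximating $\ell_q$ within a constant factor is $\NEXP$-hard.

\end{document}
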